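\documentclass[10pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\on}{\operatorname}
\newcommand{\Aut}{\on{Aut}}
\newcommand{\Div}{\on{Div}}
\newcommand{\Pic}{\on{Pic}}
\newcommand{\Ex}{\on{Ex}}
\newcommand{\Symp}{\on{Symp}}
\newcommand{\card}{\on{card}}
\newcommand{\pa}{\partial}
\newcommand{\ol}{\overline}
\newcommand{\wt}{\widetilde}
\newcommand{\AAA}{\mathbb A}
\newcommand{\FF}{\mathbb F}
\newcommand{\KK}{\mathbb K}
\newcommand{\PP}{\mathbb P}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}

\begin{document}

\title{Wild automorphisms of Weyl skew fields}
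\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The skew field of fractions $D_n$ of the $n$th Weyl algebra has three evident
kinds of automorphisms: (a) inner ones, (b) those of the Weyl algebra, and
(c) those which fix $n-1$ of the coordinates. We prove that in characteristic
zero they do not generate $\Aut(D_n)$ if $n\geq 4$. The quotient by their normal
closure maps onto a free abelian group whose rank is the cardinality of the
ground field. The automorphisms we construct stay wild when variables are added.
For $n=2,3$ we obtain only a weaker statement.
\end{abstract}

\maketitle

\subsection*{Introduction}

In \cite{Di}, Dixmier proved that the automorphism group of the first Weyl
algebra is generated by the substitutions which change only one of the two
generators. The question of generators also arises for the skew field of
fractions $D_n$ of the Weyl algebra $A_n$, which has been the basic example in
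noncommutative birational geometry since the work of Gelfand and Kirillov
(\cite{GK}). The group $\Aut(D_n)$ is much larger than $\Aut(A_n)$. It contains
inner automorphisms, gauge transformations, and a copy of the Cremona group in
$n$ variables.

The classical counterpart of $\Aut(D_n)$ is the group of birational maps of
$\AAA^{2n}$ preserving $\sum_i dp_i\wedge dx_i$. Generators were found by Blanc
for the logarithmic form on the plane (\cite{Bl}). For the form $dp\wedge dx$,
the description of the group is listed as an open problem in \cite{GZ}.

In \cite{LS}, Lin and Shinder showed that the complex Cremona group in $n\geq 4$
variables has nontrivial homomorphisms to $\ZZ$. This does not by itself decide
the question for $D_n$. The Fourier transform does not preserve the subfield of
functions of $x_1,\ldots,x_n$, so a Cremona transformation has many more possible
factorizations in $\Aut(D_n)$ than in the Cremona group. As far as we know, no
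automorphism of any $D_n$ had been shown to be wild, that is, to lie outside the
group generated by the three kinds of automorphisms listed in the abstract.

In this paper, we show that $D_n$ has wild automorphisms for each $n\geq 4$, over
each field of characteristic zero. The statements are in Section \ref{sect:1}.
The obstruction to tameness is obtained in two steps:

(1) reduction modulo large primes attaches to an automorphism of $D_n$ a
birational symplectic map of $\AAA^{2n}$ (Section \ref{sect:2});

(2) following \cite{LS}, one counts the divisors contracted by this map and by
its inverse, with opposite signs (Section \ref{sect:3}).

We also prove in Section \ref{sect:3} that these divisors, which have dimension
$2n-1$, are stably birational to varieties of dimension $n-1$. This allows us to
tell that an automorphism does not come from a smaller Weyl skew field. In
Section \ref{sect:4}, we construct examples from the symmetric square of a
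quintic curve of genus one. The theorems are proved in Section \ref{sect:5}.
Section \ref{sect:6} compares them with earlier work and states what is left open.

\section{Tame and wild automorphisms} \label{sect:1}

In this section, we define the tame subgroup of $\Aut(D_n)$ and state our results.

\subsection{Three constructions of automorphisms}

Let $k$ be a field of characteristic zero. For a commutative ring $R$, we denote
by $A_n(R)$ the Weyl algebra over $R$, with generators
$$
(u_1,\ldots,u_{2n})=(x_1,\ldots,x_n,\pa_1,\ldots,\pa_n)
$$
and relations $[u_i,u_j]=J_{ij}$. Here $J_{n+i,i}=-J_{i,n+i}=1$, and the other
entries of $J$ are zero. We set $A_n=A_n(k)$ and denote by $D_n$ its skew field
of fractions. Automorphisms are linear over the ground field.

\medskip\noindent
{\it (a) Point transformations.} Let $\varphi$ be an automorphism of
$k(x)=k(x_1,\ldots,x_n)$ and let $\varphi_i=\varphi(x_i)$. The derivations
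$\pa/\pa\varphi_i$ of $k(x)$ are elements of $k(x)[\pa_1,\ldots,\pa_n]$. The
formulas $x_i\mapsto\varphi_i$, $\pa_i\mapsto\pa/\pa\varphi_i$ define an
automorphism $\sigma_\varphi$ of this ring, and therefore of $D_n$.

\medskip\noindent
{\it (b) Gauge transformations.} A closed rational form $\sum_i a_i\,dx_i$
defines the automorphism $x_i\mapsto x_i$, $\pa_i\mapsto\pa_i+a_i$.

\medskip\noindent
{\it (c) Adding variables.} If $m\leq n$, then $D_n$ is the skew field of
fractions of $D_m\otimes A_{n-m}$. We view $\Aut(D_m)$ as a subgroup of
$\Aut(D_n)$ by means of $\sigma\mapsto\sigma\otimes\on{id}$.

\subsection{Statement of the results}

\begin{defin}
An automorphism of $D_n$ is {\it elementary} if it fixes $x_1,\ldots,x_{n-1}$.
The {\it tame group} $T_n\subset\Aut(D_n)$ is generated by the inner
automorphisms, $\Aut(A_n)$ and the elementary automorphisms. An automorphism
outside $T_n$ is {\it wild}.
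\end{defin}

We put no condition on the images of $x_n,\pa_1,\ldots,\pa_n$ under an elementary
automorphism. So $T_n$ contains all gauge transformations, the partial Fourier
transforms, the point transformations attached to birational maps
$x_n\mapsto(ax_n+b)/(cx_n+d)$ with coefficients in $k(x_1,\ldots,x_{n-1})$, and
the whole group $\Aut(D_1)$.

\begin{thm} \label{thm:main}
Let $n\geq 4$. There are a set $\cA$ with $\card(\cA)=\card(k)$, a homomorphism
$$
\chi:\Aut(D_n)\to\bigoplus_{a\in\cA}\ZZ e_a,
$$
and point transformations $\sigma_a$, $a\in\cA$, such that:

1) $\chi$ vanishes on $T_n$ and on $\Aut(D_{n-2})$;

2) $\chi(\sigma_a)=e_a$ for each $a\in\cA$;

3) for each $N\geq n$, the element $\sigma_a$ of $\Aut(D_N)$ lies outside the
normal closure of $T_N$.
\end{thm}

A free abelian group has no torsion and no nonzero divisible subgroup. We
therefore get:

\begin{cor}
For $n\geq 4$, the group of outer automorphisms of $D_n$ is neither simple nor
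perfect. The group $\Aut(D_n)$ is not generated by the conjugates of $T_n$ and of
$\Aut(D_{n-2})$, the elements of finite order, the divisible subgroups, and any
set of further elements of cardinality $<\card(k)$.
\end{cor}

If one only allows operations which leave a whole pair $(x_i,\pa_i)$ untouched,
generation fails as soon as $n=2$:

\begin{thm} \label{thm:small}
Let $n\geq 2$. The inner automorphisms, $\Aut(A_n)$ and $\Aut(D_{n-1})$ generate
a proper subgroup of $\Aut(D_n)$.
\end{thm}

\section{A classical limit for automorphisms} \label{sect:2}

For a field $\KK$, let us set
$$
K_n=\KK(U_1,\ldots,U_{2n})=\KK(X_1,\ldots,X_n,P_1,\ldots,P_n),
\qquad \{U_i,U_j\}=J_{ij}.
$$
We denote by $\Symp_n(\KK)$ the group of Poisson automorphisms of $K_n$. The
purpose of this section is to prove:

\begin{prop} \label{prop:rho}
There are an algebraically closed extension $\KK$ of $k$ and homomorphisms
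$\rho:\Aut(D_n)\to\Symp_n(\KK)$, $n\geq 1$, compatible with adding variables,
such that:

1) if $\sigma$ is inner, then $\rho(\sigma)=\on{id}$;

2) if $\sigma\in\Aut(A_n)$, then $\rho(\sigma)$ is an automorphism of $\KK[X,P]$;

3) if $\sigma(x_i)=f(x)$ with $f\in k(x)$, then $\rho(\sigma)(X_i)=f(X)$;

4) if $\sigma$ is the gauge transformation attached to $df$, $f\in k(x)$, then
$\rho(\sigma)(P_i)=P_i+(\pa f/\pa x_i)(X)$.
\end{prop}

The method is the one used for $A_n$ in \cite{Ts,BK}.

\subsection{The Weyl skew field modulo $p$ and modulo $p^2$}

Let $p$ be a prime, let $\FF=\ol\FF_p$, and let $W_p$ be the ring of Witt vectors
of length $2$ over $\FF$. The domain $A_n(\FF)$ has center $\FF[U_1,\ldots,U_{2n}]$,
where $U_i=u_i^p$. It is free over its center, with basis the ordered monomials
$u^\alpha$, $0\leq\alpha_i<p$. So its skew field of fractions $\Delta_p$ has
dimension $p^{2n}$ over its center $Z_p=\FF(U)$.

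Let $\Lambda_p$ be the localization of $A_n(W_p)$ at the central elements which
are nonzero modulo $p$. It is flat over $W_p$. If $\wt z\in A_n(W_p)$ is central
modulo $p$, then $\wt z^{\,p}$ is central. It follows that
$\Lambda_p/p\Lambda_p=\Delta_p$. Since $p^2=0$, any element of $\Lambda_p$ with
nonzero reduction is invertible. We denote reduction modulo $p$ by a bar.

For $z,z'\in Z_p$ with lifts $\wt z,\wt z'\in\Lambda_p$, define
$\{z,z'\}\in\Delta_p$ by $[\wt z,\wt z']=-p\{z,z'\}$. This is an $\FF$-linear
derivation in each argument, independent of the lifts. If $[v,w]=1$ in
$\Lambda_p$, then
\begin{equation} \label{wilson}
[v^p,w^p]=\sum_{j=1}^p\binom pj^2 j!\,w^{p-j}v^{p-j}=p!=-p.
\end{equation}
So this bracket is the Poisson bracket of $Z_p$ given by $\{U_i,U_j\}=J_{ij}$.

\begin{lemma} \label{lemma:p}
Let $v_1,\ldots,v_{2n}\in\Lambda_p$ satisfy $[v_i,v_j]=J_{ij}$, and assume that
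the $\ol v_i$ generate $\Delta_p$ as a skew field over $\FF$.

1) There is an automorphism of $\Delta_p$ taking each $u_i$ to $\ol v_i$. Its
restriction to $Z_p$ is Poisson.

2) If $\ol v_i=a^{-1}b$, where $a,b\in A_n(\FF)$ have total degree $\leq d$, then
$\ol v_i^{\,p}$ is a quotient of two polynomials in $U$ of degree $\leq d$.
\end{lemma}

{\em Proof.} 1) The elements $V_i=\ol v_i^{\,p}$ commute with all $\ol v_j$, so
they lie in $Z_p$. The $\FF(V)$-span of the ordered monomials $\ol v^\alpha$,
$0\leq\alpha_i<p$, is a finite-dimensional algebra without zero divisors. It is
therefore a skew field, so it equals $\Delta_p$. Comparing dimensions, we find
that $\FF(V)=Z_p$ and that the $\ol v^\alpha$ form a basis over $Z_p$. In
particular, the $V_i$ are algebraically independent. So $u_i\mapsto\ol v_i$
defines an injection $A_n(\FF)\to\Delta_p$, which extends to an automorphism of
$\Delta_p$. By (\ref{wilson}), we have $\{V_i,V_j\}=J_{ij}$.

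2) Let $N(a)\in\FF[U]$ be the determinant of left multiplication by $a$ in the
basis $(u^\alpha)$. The entry of index $(\alpha,\beta)$ has degree at most
$(d+|\beta|-|\alpha|)/p$ in $U$. So $N(a)^p$ has degree $\leq p^{2n}d$, and so
does $N(b)^p$. Now
$$
N(b)^p/N(a)^p=N(V_i)=V_i^{p^{2n}}.
$$
If $V_i=r/s$ in lowest terms, then $r^{p^{2n}}$ divides $N(b)^p$ and $s^{p^{2n}}$
divides $N(a)^p$. So $r$ and $s$ have degree $\leq d$. \hfill\qed\medskip

\subsection{Proof of Proposition \ref{prop:rho}}

\subsubsection{The field $\KK$}

Let $I$ be the set of triples $(R,p,\psi)$, where $R\subset k$ is a finitely
generated subring and $\psi:R\to W_p$ is a ring morphism. Each finitely generated
$R_0\subset k$ is contained in such an $R$. Indeed, after inverting one element,
$R_0$ becomes smooth over $\ZZ$. It then has a morphism to some $\ol\FF_p$, which
lifts to $W_p$ by smoothness.

We may therefore fix an ultrafilter $\cU$ on $I$ containing all the sets
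$\{(R,p,\psi)\mid R\supset R_0\}$. The words ``almost all'' refer to $\cU$. The
ultraproduct $\KK=\prod_I\ol\FF_p/\cU$ is an algebraically closed field. We embed
$k$ in it by
\begin{equation} \label{frob}
\lambda\mapsto\big(\ol{\psi(\lambda)}^{\,p}\big)_{(R,p,\psi)}.
\end{equation}
Then $K_n$ is the subfield of $\prod_I Z_p/\cU$ formed by the families of
fractions whose numerators and denominators have bounded degree.

\subsubsection{Construction of $\rho$}

Applying $\psi$ to the coefficients, we get a ring morphism
$A_n\to\prod_I\Lambda_p/\cU$. A nonzero $a\in A_n$ has a coefficient which is
invertible in almost all $R$, so the image of $a$ is invertible. The morphism
therefore extends to $D_n$. We denote it by $a\mapsto(a_\psi)$.

Let $\sigma\in\Aut(D_n)$. For almost all $\psi$, the elements
$v_i=\sigma(u_i)_\psi$ satisfy the Weyl relations. Each $u_j$ is a quotient of
two polynomials in the $\sigma(u_i)$, so for almost all $\psi$ the $\ol v_i$
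generate $\Delta_p$. Lemma \ref{lemma:p} provides automorphisms $\sigma_\psi$ of
$\Delta_p$. For each $a\in D_n$, we have
\begin{equation} \label{compat}
\ol{\sigma(a)_\psi}=\sigma_\psi(\ol{a_\psi})\quad\text{for almost all }\psi.
\end{equation}
Indeed, both sides define ring morphisms $D_n\to\prod_I\Delta_p/\cU$, and they
agree on $k$ and on the $u_i$. Taking $a=\tau(u_i)$, we get
$(\sigma\tau)_\psi=\sigma_\psi\tau_\psi$ for almost all $\psi$.

So $\Aut(D_n)$ acts on $\prod_I Z_p/\cU$ by $\KK$-linear Poisson automorphisms.
By Lemma \ref{lemma:p}, 2), the degrees of the $\sigma_\psi(U_i)$ are bounded
independently of $\psi$. The action therefore preserves $K_n$, and this defines
$\rho$. It is compatible with adding variables by construction.

\subsubsection{Properties 1)--4)}

If $\sigma$ is inner, then so are almost all $\sigma_\psi$, and they fix $Z_p$.
If $\sigma\in\Aut(A_n)$, then $\sigma_\psi^{\pm1}$ preserve $A_n(\FF)$ and its
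center. This gives 1) and 2).

For $f\in\FF(x)$, the function $f^p$ is obtained from $f$ by raising the
coefficients to the power $p$ and replacing $x$ by $X$. In view of (\ref{frob}),
this gives 3). Finally, 4) follows from Jacobson's formula
$(\pa_i+a)^p=\pa_i^p+a^p+\pa^{p-1}a/\pa x_i^{p-1}$, whose last term vanishes for
$a=\pa f/\pa x_i$. \hfill\qed

\section{Exceptional divisors of symplectic maps} \label{sect:3}

In this section, $\KK$ is an algebraically closed field of characteristic zero.
We recall the invariant of \cite{LS}, in a stable form. We then study the
divisors which can contribute to it in the symplectic case.

\subsection{Counting exceptional divisors}

Let $\cS$ be the free abelian group on the stable birational classes of
$\KK$-varieties. We write $[Y]$ or $[\KK(Y)]$ for the class of $Y$, and
$\delta(Y)$ for the least dimension of a variety in this class. The spaces
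$H^0(Y,\Omega^e_Y)$ are stable birational invariants of smooth projective
varieties. So $\delta(Y)=\dim Y$ if $Y$ is smooth, projective and has a nonzero
regular form of top degree.

Let $K$ be a finitely generated extension of $\KK$. A {\it model} of $K$ is a
smooth variety $M$, not necessarily complete, with function field $K$. Let
$\Div(M)$ be the set of local rings $\cO\subset K$ of the prime divisors of $M$.
We write $\kappa(\cO)$ for the residue field of $\cO$. Two models $M,M'$ have a
common dense open subset, so the symmetric difference $\Ex(M,M')$ of $\Div(M)$ and
$\Div(M')$ is finite. Set
\begin{equation} \label{def:c}
c(M,M')=\sum_{\cO\in\Div(M)\setminus\Div(M')}[\kappa(\cO)]
-\sum_{\cO\in\Div(M')\setminus\Div(M)}[\kappa(\cO)]\ \in\cS.
\end{equation}
Then $c(M,M'')=c(M,M')+c(M',M'')$.

For $\theta\in\Aut(K)$, let $\theta M$ be the model whose local rings are the
images by $\theta$ of those of $M$. We have $c(\theta M,\theta M')=c(M,M')$. These
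two identities show that $c(\theta):=c(M,\theta M)$ does not depend on $M$, and
that $c:\Aut(K)\to\cS$ is a homomorphism.

\begin{lemma} \label{lemma:c}
Let $\theta\in\Aut(K)$.

1) Assume that $\theta$ is the identity on a subfield $F\supset\KK$. Then
$c(\theta)$ is given by formula (\ref{def:c}) for the pair $(M,\theta M)$, where
$M$ is any smooth $F$-variety with function field $K$, and residue fields are
viewed as extensions of $\KK$.

2) Assume that $K=L(z_1,\ldots,z_r)$ with the $z_i$ algebraically independent
over $L$, and that $\theta$ induces automorphisms of $L$ and of
$L[z_1,\ldots,z_r]$. Then $c(\theta)=c(\theta_{|L})$.
\end{lemma}

{\em Proof.} 1) Choose a morphism of models $\mathcal M\to B$ with $\KK(B)=F$ and
with generic fiber $M$. Then $\theta\mathcal M$ also maps to $B$. The elements of
$\Ex(\mathcal M,\theta\mathcal M)$ which contain $F$ are those of
$\Ex(M,\theta M)$. The other ones lie over finitely many proper closed subsets of
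$B$, and they disappear when we remove these subsets from $B$.

2) Let $M$ be a model of $L$. Choose a common dense affine open subset $U$ of $M$
and $\theta M$, so small that $\KK[U][z]=\KK[U][\theta(z)]$. Then $U\times\AAA^r$
is open in both $M\times\AAA^r$ and $\theta(M\times\AAA^r)$. Since
$[Y\times\AAA^r]=[Y]$, we get $c(\theta)=c(M,U)-c(\theta M,U)=c(\theta_{|L})$.
\hfill\qed\medskip

We will use the following result.

\begin{thm}[\cite{LSZ}] \label{thm:LSZ}
Let a birational self-map of a smooth projective surface over a perfect field $F$
be factored into blow-ups and blow-downs of closed points. Then the points blown
up and the points blown down give the same collection of $F$-schemes, up to
isomorphism and counted with multiplicities.
\end{thm}

\begin{prop} \label{prop:elem}
If $\theta\in\Symp_n(\KK)$ fixes $X_1,\ldots,X_{n-1}$, then $c(\theta)=0$.
\end{prop}

{\em Proof.} Set $F=\KK(X_1,\ldots,X_{n-1})$. The Poisson centralizer of $F$ is
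$L=F(X_n,P_n)$, so $\theta(L)=L$. For $i<n$, the element $\theta(P_i)-P_i$
Poisson-commutes with $F$, so it lies in $L$. By Lemma \ref{lemma:c}, 2), we have
$c(\theta)=c(\theta_{|L})$.

Now $\theta_{|L}$ is a birational self-map of $\PP^2_F$. By Lemma \ref{lemma:c},
1), we may compute $c(\theta_{|L})$ from a factorization over $F$. The blow-up of
a closed point $x$ contributes $\pm[\kappa(x)]$, and a blow-down contributes with
the opposite sign. The sum is zero by Theorem \ref{thm:LSZ}. \hfill\qed

\subsection{The structure of exceptional divisors}

We denote by $\AAA$ the model $\on{Spec}\KK[X,P]$ of $K_n$.

\begin{prop} \label{prop:leaf}
Let $\theta\in\Symp_n(\KK)$ and $\cO\in\Ex(\AAA,\theta\AAA)$. Then $\kappa(\cO)$
is the function field of $Y\times\AAA^n$ for some variety $Y$ of dimension $n-1$.
\end{prop}

{\em Proof.} Applying $\theta^{-1}$ if necessary, we may assume that $\cO$ belongs
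to $\Div(\theta\AAA)$ and not to $\Div(\AAA)$. Then $\omega=\sum_i dP_i\wedge dX_i$
is a regular and nondegenerate form over $\cO$. Let $v$ be the valuation of $\cO$,
let $\mathfrak m$ be its maximal ideal, and let $\kappa=\kappa(\cO)$. Set
$F=\KK(X)$.

\medskip
{\it Step 1: $v$ is nontrivial on $F$.} Assume that $F\subset\cO$. Then $\cO$ is
essentially smooth over $F$, and the $dX_i$ are linearly independent modulo
$\mathfrak m$. The Hamiltonian vector fields $\pm\pa/\pa P_i$ of the $X_i$ are
therefore regular and independent modulo $\mathfrak m$. So they form a basis of
$\on{Der}_F(\cO)$, and the $dP_i$ form a basis of $\Omega_{\cO/F}$. In
characteristic zero, the differential of a function with a pole has a pole, so
$P_i\in\cO$. The morphism $\on{Spec}\cO\to\AAA^n_F$ is then unramified, so
$\kappa$ is finite over the residue field of the center of $v$. This center is
thus a divisor, and $\cO\in\Div(\AAA)$, a contradiction.

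\medskip
{\it Step 2: adapted coordinates.} The residue field of $\cO$ has the largest
possible transcendence degree. So the restriction of $v$ to any intermediate field
$F\subset L\subset K_n$ is divisorial, and its residue field has transcendence
degree $\on{tr.deg}(L)-1$. Choose $s\in F$ with $v(s)>0$, and
$y_1,\ldots,y_{n-1}\in F\cap\cO$ with algebraically independent residues. Then
$(s,y)$ is a transcendence basis of $F$. Define $\pi,\eta_i$ by
$$
\sum_{i=1}^n P_i\,dX_i=\pi\,ds+\sum_{i=1}^{n-1}\eta_i\,dy_i.
$$
Setting $L=F(\pi)$, we have $K_n=L(\eta_1,\ldots,\eta_{n-1})$ and
\begin{equation} \label{omega}
\omega=d\pi\wedge ds+\sum_i d\eta_i\wedge dy_i.
\end{equation}
Let $t$ be a uniformizer of $\cO\cap L$, and let $\kappa_1$ be the residue field
of this ring. Choose $w\in\cO\cap L$ so that the residues of $(w,y)$ form a
transcendence basis of $\kappa_1$.

\medskip
{\it Step 3: $v(t)=1$.} Set $\Theta=dy_1\wedge\cdots\wedge dy_{n-1}$. On a
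symplectic vector space of dimension $2n$, the product with the symplectic form is
injective on $(n-1)$-forms. So $\omega\wedge\Theta$ has order $0$ in the free
module $\Omega^{n+1}_{\cO/\KK}$. By (\ref{omega}), it is a form of top degree on $L$:
$$
\omega\wedge\Theta=d\pi\wedge ds\wedge\Theta
=\varepsilon\,t^l\,dt\wedge dw\wedge\Theta,
$$
where $\varepsilon$ is a unit and $l\in\ZZ$. If $e=v(t)$, the right side has order
$el+e-1$. So $e(l+1)=1$ and $e=1$.

\medskip
{\it Step 4: the poles of $\eta_i$ come from $L$.} Choose
$z_1,\ldots,z_{n-1}\in\cO$ so that the residues of $(w,y,z)$ form a transcendence
basis of $\kappa$. Then $(dt,dw,dy,dz)$ is a basis of $\Omega_{\cO/\KK}$. The
derivation $\pa_t$ of the dual basis preserves $\cO$ and $L$. Its kernels in the
completions of $K_n$ and $L$ are coefficient fields. They identify these
completions with $\kappa((t))\supset\kappa_1((t))$, and $\pa_t$ with $d/dt$.

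By (\ref{omega}), the coefficient of $dt\wedge dy_i$ in $\omega$ is
$\pa_t\eta_i+b_i$ with $b_i\in L$. This coefficient lies in $\cO$. So the
coefficients of the negative powers of $t$ in $\eta_i$ belong to $\kappa_1$. As
$L$ is dense in $\kappa_1((t))$, there is $h_i\in L$ such that
$\eta'_i=\eta_i-h_i$ lies in $\cO$.

\medskip
{\it Step 5: the residue field.} Up to sign, the Hamiltonian vector field of $y_i$
is the $L$-linear derivation $\pa/\pa\eta_i$. It preserves $\cO$ and kills $t$, so
it induces a $\kappa_1$-linear derivation of $\kappa$. This derivation takes the
residue of $\eta'_j$ to $\delta_{ij}$. The residues of the $\eta'_j$ are therefore
algebraically independent over $\kappa_1$. It follows that $v$ is the Gauss
extension of $v_{|L}$ to $L(\eta')$, so $\kappa$ is purely transcendental of
degree $n-1$ over $\kappa_1$.

Finally, $L=F(\pi)$, and $\kappa_1$ is transcendental over the residue field
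$\kappa_0$ of $\cO\cap F$. In this situation, the ruled residue theorem
(\cite{Oh}) says that $\kappa_1$ is a simple transcendental extension of a finite
extension of $\kappa_0$. We take for $Y$ a model of this finite extension.
\hfill\qed

\section{A family of Cremona transformations} \label{sect:4}

We first recall how a quintic curve of genus one gives rise to a birational
self-map of $\PP^3$. We then let the curve vary over a base of dimension $n-3$.

\subsection{Secant lines and the Abel--Jacobi map}

The next statement is due to Lin and Shinder (\cite{LS}). The threefold $T$ used
in its proof is No.~2-17 in the list of \cite{MM}. We include the argument.

\begin{prop} \label{prop:link}
Let $F$ be a field of characteristic zero, and let $C\subset\PP^4_F$ be a smooth
curve of genus one, embedded by a complete linear system of degree $5$. There are
a smooth quadric $Q\supset C$ with an $F$-point, and a curve $C'\subset\PP^3_F$
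isomorphic to $\Pic^2(C)$, such that the blow-up of $Q$ along $C$ is isomorphic to
the blow-up of $\PP^3_F$ along $C'$.
\end{prop}

{\em Proof.} The ideal of $C$ is generated by a $5$-dimensional space of quadrics
(\cite{Hu}). A general member $Q$ is smooth outside $C$ by Bertini's theorem. It
is smooth along $C$, because these quadrics generate the rank $3$ bundle
$N^*_C(2)$. A hyperplane section of $C$ contains a point of odd degree, so $Q$ has
an $F$-point by Springer's theorem (\cite{Sp}).

Let $T$ be the blow-up of $Q$ along $C$, with exceptional divisor $E$ and
hyperplane class $H$. The quadrics through $C$, taken modulo $Q$, define a morphism
$q:T\to\PP^3_F$ with $q^*\cO(1)=\cO(2H-E)$. We study it over $\ol F$. We have
$$
H^3=2,\quad H^2E=0,\quad HE^2=-5,\quad E^3=-15,
$$
so $(2H-E)^3=1$ and $q$ is birational. The Picard number of $T$ is $2$, and
$-K_T=H+(2H-E)$ is the sum of two nonproportional nef classes, so it is ample. By
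Mori's classification of extremal contractions of smooth threefolds (\cite{Mo}),
$q$ is the blow-up of a point or of a smooth connected curve. The first case is
excluded, because $K_T-q^*K_{\PP^3}=5H-3E$ is not divisible by $2$. So $q$ blows
up a curve $C'$, which is defined over $F$.

A fiber $\ell$ over $C'$ satisfies $(2H-E)\ell=0$ and $(3H-E)\ell=1$, so $H\ell=1$
and $E\ell=2$. It is thus the strict transform of a line of $Q$ meeting $C$ in a
divisor of degree $2$. Conversely, all such lines are contracted by $q$. We get an
injective map from $C'$ to the symmetric square $C^{(2)}$, defined over $F$.

The polar form of $Q$ is a nonzero symmetric section of
$\cO_C(1)\boxtimes\cO_C(1)$ vanishing on the diagonal. It defines a divisor
$\Delta+R$ on $C^{(2)}$, where $\Delta$ is the diagonal and $R$ is effective.
Outside $\Delta$, the support of $R$ consists of the secant lines contained in $Q$,
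so it agrees with the image of $C'$. On a fiber of the Abel--Jacobi map
$C^{(2)}\to\Pic^2(C)$, the divisor $\Delta+R$ has degree $5$ and $\Delta$ has
degree $4$. So $R$ has exactly one horizontal component, which has degree one over
$\Pic^2(C)$ and is not $\Delta$. Therefore $C'\to\Pic^2(C)$ is an isomorphism.
\hfill\qed\medskip

Projection from an $F$-point of $Q$ identifies the blow-up of this point with the
blow-up of another $\PP^3_F$ along a conic $\Gamma$. So $F(Q)$ has two models
isomorphic to $\PP^3_F$. They differ by an $F$-automorphism $\varphi_C$ of
$F(Q)\simeq F(\PP^3)$. If $F$ is a rational function field over $\KK$, Lemma
\ref{lemma:c}, 1) gives
\begin{equation} \label{c:link}
c(\varphi_C)=[C]-[\Pic^2(C)]+[\Gamma]-[\on{pt}].
\end{equation}
Here the brackets denote the classes of the function fields over $\KK$.

\subsection{Twisted quintics}

Let $n\geq 4$, $m=n-3$ and $d=m+1$. Set
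$$
F=k(t_1,\ldots,t_m),\qquad g=1+t_1^{5d}+\cdots+t_m^{5d}.
$$
For all but finitely many $a\in k^\times$, Bianchi's equations
\begin{equation} \label{bianchi}
z_i^2+a\,z_{i+2}z_{i+3}-a^{-1}z_{i+1}z_{i+4}=0,\qquad i\in\ZZ/5,
\end{equation}
define a smooth elliptic normal quintic $E_a$, and $j(E_a)$ is a nonconstant
rational function of $a$ (\cite{Hu}). Let $y^5=g$, and substitute $z_i=y^iw_i$,
$0\leq i\leq 4$, in (\ref{bianchi}). After division by powers of $y$, the equations
have coefficients in $F$. They define a quintic $C_a\subset\PP^4_F$, isomorphic to
$E_a$ over $F(y)$. We set $\varphi_a=\varphi_{C_a}$, and view it as an automorphism
of $F(\PP^3)\simeq k(x_1,\ldots,x_n)$.

We now extend scalars from $k$ to $\KK$, and fix a primitive fifth root of unity
$\zeta$. The fixed points in $\PP^4$ of $z_i\mapsto\zeta^iz_i$ are the coordinate
points, which do not lie on $E_a$. So this map acts on $E_a$ as the translation by
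a point $\tau$ of order $5$. Let $B$ be the cyclic cover of $\PP^m$ given by
$y^5=g$. It is smooth and connected. For $s=1,2$, set
$$
Y_{a,s}=(E_a\times B)/(\ZZ/5),\qquad\text{the generator acting by }
(e,y)\mapsto(e+s\tau,\zeta y).
$$
The action is free, so $Y_{a,s}$ is smooth and projective, of dimension $n-2$. The
generic fiber of $Y_{a,1}\to\PP^m$ is $C_a$. Translation by $\tau$ acts on
$\Pic^2(E_a)\simeq E_a$ as translation by $2\tau$, so the generic fiber of
$Y_{a,2}\to\PP^m$ is $\Pic^2(C_a)$. Formula (\ref{c:link}) becomes
\begin{equation} \label{c:phi}
c(\varphi_a)=[Y_{a,1}]-[Y_{a,2}]+[\Gamma_a]-[\on{pt}],
\end{equation}
where $\Gamma_a$ is a conic bundle of dimension $n-2$.

Set $E'_a=E_a/\langle\tau\rangle$. An elliptic curve has finitely many
$5$-isogenous curves, so the map $a\mapsto j(E'_a)$ has finite fibers. We may
therefore fix a subset $\cA\subset k$ with $\card(\cA)=\card(k)$, on which this map
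is defined, injective, and omits the values $0$ and $1728$.

\begin{lemma} \label{lemma:distinct}
The classes $[Y_{a,s}]$, $a\in\cA$, $s\in\{1,2\}$, are pairwise distinct. Each
$Y_{a,s}$ has a nonzero regular form of degree $n-2$.
\end{lemma}

{\em Proof.} For a smooth projective $Y$, consider the abelian variety $\Pic^0(Y)$
with the function $h(\mathcal L)=\dim H^0(Y,\Omega_Y^{m+1}\otimes\mathcal L)$.
This pair is unchanged by birational morphisms of smooth projective varieties and
by products with projective spaces. So it is a stable birational invariant. Let us
compute it for $Y=Y_{a,s}$.

The projection $Y\to E'_a$ has connected fibers. The invariant regular $1$-forms on
$B$ come from $\PP^m$, so they vanish, and $Y$ has irregularity one. Therefore
$\Pic^0(Y)=\Pic^0(E'_a)$.

The regular $m$-forms on $B$ are the sums
$$
\sum_{j=1}^4 y^{-j}f_j(t)\,dt_1\wedge\cdots\wedge dt_m,\qquad \deg f_j\leq jd-m-1.
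$$
The $j$th summand has dimension $h_j=\binom{jd-1}{m}$. Setting $h_0=0$, we have
$h_0<h_1<\cdots<h_4$.

Let $\nu:E_a\to E'_a$ be the isogeny. The canonical form of $E_a$ is invariant
under translations, so
$$
H^0(Y,\Omega^{m+1}_Y\otimes\mathcal L)=
\big(H^0(E_a,\nu^*\mathcal L)\otimes H^0(B,\Omega_B^m)\big)^{\ZZ/5}.
$$
This space is zero unless $\nu^*\mathcal L$ is trivial. The kernel of $\nu^*$ is
cyclic of order $5$. Let $\mathcal L_0$ be the generator such that $\tau$ acts on
$H^0(E_a,\nu^*\mathcal L_0)$ by $\zeta$. Then
\begin{equation} \label{h}
h(\mathcal L_0^r)=h_j,\qquad j\equiv sr \bmod 5.
\end{equation}
So $h$ has a unique maximum, at $\mathcal L_0^{-1}$ if $s=1$ and at
$\mathcal L_0^2$ if $s=2$.

The curve $\Pic^0(Y)$ determines $a\in\cA$. Its only automorphisms are $\pm1$, and
neither takes $\mathcal L_0^{-1}$ to $\mathcal L_0^2$. This proves the first
statement.

By (\ref{h}), $Y$ has a nonzero regular form of degree $m+1=n-2$ with values in
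$\mathcal L_0$. It is in this sense, with coefficients in a line bundle of
$\Pic^0(Y)$, that the second statement is meant and will be used.
\hfill\qed\medskip

\begin{cor} \label{cor:Y}
We have $\delta(Y_{a,s})=n-2$. The class $[Y_{a,s}]$ differs from $[\on{pt}]$ and
from all $[\Gamma_b]$.
\end{cor}

{\em Proof.} The stable birational invariant $h$ is nonzero for $Y_{a,s}$. It is
identically zero for a variety of dimension $<n-2$. It is also identically zero for
a conic bundle of dimension $n-2$, because the canonical bundle has negative degree
on the general fiber. \hfill\qed

\section{Proofs of Theorems \ref{thm:main} and \ref{thm:small}} \label{sect:5}

We take $\KK$ and $\rho$ as in Proposition \ref{prop:rho}, and consider the
homomorphisms
$$
\gamma=c\circ\rho:\Aut(D_n)\to\cS.
$$
By Lemma \ref{lemma:c}, 2), $\gamma(\sigma)$ does not change when variables are added.

\subsection{Values of $\gamma$}

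\begin{prop} \label{prop:gamma}
Let $n\geq 1$.

1) $\gamma$ vanishes on $T_n$.

2) For a point transformation, we have $\gamma(\sigma_\varphi)=c(\varphi)$, where
$\varphi$ is extended to $\KK(X)$.

3) The image of $\gamma$ is contained in the span of the classes $[Y]$ with
$\delta(Y)\leq n-1$.
\end{prop}

{\em Proof.} 1) If $\sigma$ is inner or belongs to $\Aut(A_n)$, then
$\rho(\sigma)\AAA=\AAA$ by Proposition \ref{prop:rho}, 1) and 2). So
$\gamma(\sigma)=0$. If $\sigma$ is elementary, then $\rho(\sigma)$ fixes
$X_1,\ldots,X_{n-1}$ by Proposition \ref{prop:rho}, 3), and Proposition
\ref{prop:elem} applies.

2) Set $\theta=\rho(\sigma_\varphi)$. By Proposition \ref{prop:rho}, 3), we have
$\theta(X_j)=\varphi_j(X)$. Since $\theta$ is Poisson,
$$
\sum_l\frac{\pa\theta(P_i)}{\pa P_l}\frac{\pa\varphi_j}{\pa X_l}
=\{\theta(P_i),\theta(X_j)\}=\delta_{ij}.
$$
So $\theta(P)$ is an invertible affine function of $P$ with coefficients in
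$\KK(X)$. We conclude by Lemma \ref{lemma:c}, 2).

3) follows from Proposition \ref{prop:leaf}. \hfill\qed

\subsection{Proof of Theorem \ref{thm:main}}

Let $\cA$ and $\varphi_a$ be as in Section \ref{sect:4}, and set
$\sigma_a=\sigma_{\varphi_a}$. Define
$$
\chi(\sigma)=\sum_{a\in\cA}
\big(\text{coefficient of }[Y_{a,1}]\text{ in }\gamma(\sigma)\big)\,e_a.
$$
The sum is finite by Lemma \ref{lemma:distinct}, and $\chi$ is a homomorphism.

By Proposition \ref{prop:gamma}, 1), $\chi$ vanishes on $T_n$. If
$\sigma\in\Aut(D_{n-2})$, then by Proposition \ref{prop:gamma}, 3), only classes
with $\delta\leq n-3$ occur in $\gamma(\sigma)$. So $\chi(\sigma)=0$ by Corollary
\ref{cor:Y}. This proves 1).

By Proposition \ref{prop:gamma}, 2), $\gamma(\sigma_a)$ is the right side of
(\ref{c:phi}). Lemma \ref{lemma:distinct} and Corollary \ref{cor:Y} then give
$\chi(\sigma_a)=e_a$, which is 2).

In particular, $\gamma(\sigma_a)\neq 0$. This remains true in $\Aut(D_N)$, where
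$\gamma$ vanishes on the normal closure of $T_N$. This proves 3). \hfill\qed

\subsection{Proof of Theorem \ref{thm:small}}

Let $G$ be the set of all $\theta\in\Symp_n(\KK)$ such that
$\delta(\kappa(\cO))\leq n-2$ for each $\cO\in\Ex(\AAA,\theta\AAA)$. We have
$$
\Ex(\AAA,\theta\theta'\AAA)\subset
\Ex(\AAA,\theta\AAA)\cup\theta\Ex(\AAA,\theta'\AAA),
\qquad
\Ex(\AAA,\theta^{-1}\AAA)=\theta^{-1}\Ex(\AAA,\theta\AAA),
$$
so $G$ is a subgroup. It contains the images by $\rho$ of the inner automorphisms
and of $\Aut(A_n)$. It also contains $\rho(\Aut(D_{n-1}))$. Indeed, the exceptional
divisors of such a map are the products with $\AAA^2$ of those of an element of
$\Symp_{n-1}(\KK)$, and Proposition \ref{prop:leaf} applies to the latter.

Now set $f=1+x_1^{n+1}+\cdots+x_n^{n+1}$. Let $\sigma$ be the gauge transformation
attached to $d(1/f)$, and let $\theta=\rho(\sigma)$. By Proposition \ref{prop:rho},
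4), $\theta(P_1)$ has a pole along the divisor $\{f(X)=0\}$ of $\AAA$. The local
ring of this divisor therefore belongs to $\Ex(\AAA,\theta\AAA)$. The divisor is
stably birational to the Fermat hypersurface of degree $n+1$ in $\PP^n$, which has
a nonzero regular $(n-1)$-form. So $\theta\notin G$. \hfill\qed

\begin{remark}
The same proofs apply to the Poisson field $k(x_1,\ldots,x_n,p_1,\ldots,p_n)$, with
$\rho$ replaced by extension of scalars and $\sigma_\varphi$ by the cotangent lift
of $\varphi$. So for $n\geq 4$, its group of Poisson automorphisms is not generated
by the polynomial ones and those which fix $x_1,\ldots,x_{n-1}$.
\end{remark}

\section{Relation with earlier work} \label{sect:6}

\subsection{The work of Lin and Shinder}

The invariant $c$, the use of the pair $(C,\Pic^2(C))$, and the idea of taking $C$
over a function field in order to obtain Cremona transformations in more variables
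all come from \cite{LS}. The vanishing theorem for surfaces is due to Lin, Shinder
and Zimmermann (\cite{LSZ}). Section \ref{sect:4} is an explicit version of their
construction, arranged so that the two centers are visibly not stably birational.
The argument for Theorem \ref{thm:small} is modeled on that of Hudson and Pan for
Cremona groups (\cite{Pa}).

\subsection{Reduction modulo $p$}

The action on the center in characteristic $p$ and its Poisson property are due to
Tsuchimoto (\cite{Ts}) and to Belov-Kanel and Kontsevich (\cite{BK}). Tikaradze
(\cite{Ti}) applied reduction modulo $p$ to skew fields of fractions, in connection
with the noncommutative Noether problem.

\subsection{Relation with the present work}

What we add is that these two methods combine into an invariant of the whole group
$\Aut(D_n)$, that this invariant vanishes on all automorphisms fixing $n-1$
coordinates, and that its values obey the bound of Proposition \ref{prop:leaf}.

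Two questions are not answered here. We do not know whether $\Aut(D_n)=T_n$ for
$n=2,3$. Also, our wild automorphisms are point transformations, and we do not know
whether $T_n$ and all point transformations together generate $\Aut(D_n)$.

\end{document}
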